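# Exact scaling exponents of Burgers turbulence with power-law forcing

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the scaling exponents of Burgers' equation driven by a white-in-time Gaussian force with spectrum $p^\beta$, in any dimension $d$ and throughout the non-perturbative regime $\beta<1-d$. The force is a gradient, which is no restriction for $d=1$. No truncation or closure is made.

We prove that the velocity structure functions have the bifractal exponents $\zeta_q=\min(qh,1)$, with $h=\min[1,(1-d-\beta)/3]$. For $qh\neq1$ and $\beta\neq-d-2$ the upper and lower bounds differ only by a constant factor, uniformly in the viscosity and in the cut-off of the force. This settles a conjecture that goes back to Chekhlov and Yakhot. We also show that the potential roughens with exponents $\chi=1+h$ and $z=1-h$ along a line that ends at $\beta=-d-2$. The relation $\zeta_2=2(\chi-1)$, on which truncated renormalisation group treatments rely, fails for $\chi>3/2$.

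# 1 Introduction

> "Big whirls have little whirls that feed on their velocity, and little whirls have lesser whirls and so on to viscosity."
>
> L. F. Richardson [1]

A fluid that is stirred in the same way on all scales might be expected to inherit the self-similarity of its forcing. Dimensional analysis would then give all of its exponents. A turbulent flow, however, builds singular structures of its own. They are rare, but can be strong enough to dominate an average. Deciding which observables follow the force and which follow the singularities is the problem of intermittency.

Burgers' equation with a power-law force is the simplest non-linear system in which the two mechanisms compete [2]. The perturbative Renormalisation Group (RG) describes it when the force acts mainly on small scales [3,4], and the Functional Renormalisation Group (FRG) reaches further [5,6]. In particular, Mathey [7,8] solved truncated FRG fixed point equations asymptotically and found a continuum of fixed points. Its roughness exponents are $1/2<\chi<2$ for $d=1$, and $3/2<\chi<2$ for $d>1$ with a vortical force. That calculation resolves the two-point function only, and its error is not controlled.

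In this work we replace the truncation by inequalities. We keep the RG idea of removing one momentum shell at a time, but apply it to the force in each realisation of the flow. This yields the exponents of all orders.

## 1.1 Summary

**Section 2 - Burgers Turbulence.** We define the model, review what is known and state the main result, Eqs. (2.6) to (2.9). We then recall the path integral and a sum rule that follows from Galilei invariance.

**Section 3 - Lowering the Cut-off.** This section contains the central new estimate. We remove the small scales of the force shortly before the flow is observed, and bound the resulting change. All upper bounds follow from this.

**Section 4 - Ramps and Shocks.** We prove the matching lower bounds. The low orders come from the linear response to one shell and the high orders from shocks.

**Section 5 - Implications for the Fixed Points.** We compare with Ref. [7] and discuss the Kolmogorov case $d=1$, $\beta=-1$.

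**Appendices A and B** contain two auxiliary estimates.

# 2 Burgers Turbulence

In this section we set up the problem and state the result. We consider

$$\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v-\nu\nabla^2\mathbf v=\mathbf f,\qquad \mathbf v=\nabla\theta,\qquad \mathbf f=\nabla\partial_tW,$$

on the torus $(\mathbb R/2\pi\mathbb Z)^d$. The potential obeys the Kardar–Parisi–Zhang equation

$$\mathrm d\theta=\Big(\nu\nabla^2\theta-\tfrac12|\nabla\theta|^2\Big)\mathrm dt+\mathrm dW,\tag{2.1}$$

$$W=\sum_{\mathbf p\in\mathbb Z^d,\;0<p\le\Lambda}\sqrt{U(p)}\,\big[B_{\mathbf p}(t)\cos\mathbf p\cdot\mathbf x+B'_{\mathbf p}(t)\sin\mathbf p\cdot\mathbf x\big],\qquad U(p)=p^{\beta-2}.\tag{2.2}$$

Here $p=|\mathbf p|$, and $B_{\mathbf p}$, $B'_{\mathbf p}$ are independent standard Brownian motions. The force has spectrum $p^\beta$. For $d=1$ this is the model of Ref. [7].

We take $0<\nu\le1$ and $1\le\Lambda<\infty$, so that $\theta$ is smooth in space. The initial potential is any smooth periodic function independent of $W$, and we condition on it. The steady state, which exists and is unique [9], is a special case. The flow is observed at time $T$.

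An overbar denotes the spatial mean and $\mathbb E$ the average over the force. We write $\langle X\rangle=\mathbb E\overline X$ and $\|X\|_q=\langle|X|^q\rangle^{1/q}$, and $P$ is the probability associated with $\langle\cdot\rangle$. If $X$ depends on a unit vector $\mathbf e$, the brackets include the uniform average over $\mathbf e$. We set $X_\pm=\max(\pm X,0)$.

Positive constants $c$ and $C$ may change from line to line. They depend only on $d$, $\beta$ and the order of the moment considered. The notation $X\asymp Y$ means $cY\le X\le CY$.

## 2.1 Scaling and correlation functions

The longitudinal increment and the structure functions are

$$\delta_r(\mathbf x)=\mathbf e\cdot[\mathbf v(T,\mathbf x+r\mathbf e)-\mathbf v(T,\mathbf x)],\qquad S_q(r)=\langle|\delta_r|^q\rangle\sim r^{\zeta_q}.\tag{2.3}$$

We measure the roughness of the potential with two Galilei invariant quantities,

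$$\Delta_r\theta(\mathbf x)=\theta(\mathbf x+r\mathbf e)+\theta(\mathbf x-r\mathbf e)-2\theta(\mathbf x),\qquad w(r,T)=\|\theta-Q_r\theta\|_1,\tag{2.4}$$

where $Q_r$ is the average over a ball of radius $r$. Note that $\langle\delta_r\rangle=\langle\Delta_r\theta\rangle=0$.

For a spatially smooth force the situation is understood. The inviscid steady state for $d=1$ was constructed in Ref. [10], and Boritchev [9] proved $\zeta_q=\min(q,1)$ for potential flows in all dimensions. His proof uses bounds on derivatives of the force. These diverge with $\Lambda$ when $\beta\ge-d-2$.

For rougher forces, Chekhlov and Yakhot [11] observed $\zeta_q\cong\min(q/3,1)$ at $d=1$, $\beta=-1$. The natural extension to $-3<\beta<0$ is $\zeta_q=\min(-q\beta/3,1)$ [2], although genuine multiscaling has also been argued for [12]. Mitra, Bec, Pandit and Frisch [13] measured deviations from the bifractal law, attributed them to sub-leading terms and concluded that the law is likely to hold. Later numerical studies include Refs. [14,15]. To our knowledge no proof has been given for any $\beta$ between $-d-2$ and $1-d$.

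The closest rigorous results concern ground states of pinned, discrete-time polymers in a fractional Brownian environment [16,17]. In our notation they give the values of $\chi$ and $z$ for $-d<\beta<2-d$. They do not treat velocity increments or viscosity.

**Main result.** Let $\beta<1-d$ and $\beta\neq-d-2$, and define

$$h=\min\Big(1,\frac{1-d-\beta}3\Big),\qquad\chi=1+h,\qquad z=1-h.\tag{2.5}$$

The inertial range is $C\max(\nu^{1/\chi},\Lambda^{-1})\le r\le c$. In this range, for every $T\ge6$ and $q>0$,

$$\boxed{\,S_q(r)\asymp r^{\min(qh,\,1)}\quad\text{if }qh\ne1,\,}\tag{2.6}$$

$$c\,r\le S_{1/h}(r)\le C\,r\log(1/r).\tag{2.7}$$

The logarithm is absent if $h=1$. Only the negative increments are intermittent. For all $r\le1$, $T\ge2$ and $q,s>0$,

$$\langle(\delta_r)_+^q\rangle\le Cr^{qh},\qquad P(\delta_r\le-s)\le C\,r\,s^{-1/h}(1+s)^{-q}.\tag{2.8}$$

Finally, if $h<1$ and the fluid starts from rest, then in the inertial range and for every $T>0$,

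$$w(r,T)\asymp r^\chi\min\big(1,T/r^z\big)^{1/2}.\tag{2.9}$$

At the marginal value $\beta=-d-2$ we obtain $\zeta_q=\min(q,1)$, with bounds that differ by an arbitrarily small power of $r$.

## 2.2 Functional treatment

The following identities remain valid if the modes of Eq. (2.2) are multiplied by deterministic, time-dependent amplitudes.

The field $Z=e^{-\theta/2\nu}$ obeys a linear equation, whose solution is

$$Z(T,\mathbf x)=\int\mathcal D\gamma\;Z(t,\gamma_t)\exp\Big[-\frac1{2\nu}\int_t^T\mathrm dW(t',\gamma_{t'})\Big].\tag{2.10}$$

Here $\mathcal D\gamma$ is the Wiener measure, with diffusivity $\nu$, of paths in $\mathbb R^d$ that run backwards from $\gamma_T=\mathbf x$. We write $\mathsf M$ for the normalised average with the weight (2.10), and $\gamma'$ for an independent replica of $\gamma$.

The function $\mathcal T_tf(\mathbf x)=\mathsf M[f(\gamma_t)]$ is a ratio of two solutions of the linear equation. It is therefore the value at time $T$ of the solution of

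$$\partial_tf+\mathbf v\cdot\nabla f=\nu\nabla^2f\tag{2.11}$$

that starts from $f$ at time $t$.

Galilei invariance gives a sum rule, known as statistical tilt symmetry [18]. Inserting $e^{\mathbf J\cdot(\gamma_t-\mathbf x)}$ in Eq. (2.10) gives the paths a drift $2\nu\mathbf J$. Hence

$$Z(T,\mathbf x)\,\mathsf M\big[e^{\mathbf J\cdot(\gamma_t-\mathbf x)}\big]=e^{\nu J^2(T-t)}\,\tilde Z\big(T,\mathbf x+2\nu(T-t)\mathbf J\big).$$

The field $\tilde Z$ starts from $Z(t)$ and is driven by $\mathrm dW(t',\mathbf y-2\nu(t'-t)\mathbf J)$. This noise has the same law as $\mathrm dW$, because the latter is homogeneous and white in time. Thus $\langle\log\tilde Z\rangle=\langle\log Z\rangle$. Taking logarithms and adding the results for $\pm\mathbf J$, we get

$$\big\langle\log\mathsf M[\cosh\mathbf J\cdot(\gamma_t-\gamma_t')]\big\rangle=2\nu J^2(T-t).\tag{2.12}$$

The logarithm is non-negative. We divide by $J^2$ and let $J\to0$. Fatou's lemma and $1-\cos y\le y^2/2$ give

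$$\big\langle1-|\mathsf M[e^{i\mathbf p\cdot\gamma_t}]|^2\big\rangle\le2\nu p^2(T-t).\tag{2.13}$$

# 3 Lowering the Cut-off

In this section we prove the upper bounds. We first control the curvature of $\theta$ when the force has no small scales. We then compare the full solution with such a cut-off solution and translate the outcome into velocity increments.

Only two properties of the spectrum are needed. For $K\ge1$,

$$D_K\equiv\sum_{p\le K}p^4U(p)\le CK^{3z},\qquad\sum_{p>K/2}U(p)\le\sigma_K^2\equiv CK^{-1-3h}.\tag{3.1}$$

## 3.1 Moment equations

Consider a field that obeys

$$\mathrm d\phi=(\nu\nabla^2\phi-\mathbf v\cdot\nabla\phi+b)\,\mathrm dt+\mathrm dX,$$

where the noise $X$ has variance at most $\kappa$ per unit time at each point. We apply Itô's formula to $e^\phi$ and integrate by parts. The viscous term becomes $-\nu\overline{e^\phi|\nabla\phi|^2}\le0$, so that

$$\frac{\mathrm d}{\mathrm dt}\langle e^\phi\rangle\le\big\langle(\nabla\cdot\mathbf v+b+\kappa/2)\,e^\phi\big\rangle.\tag{3.2}$$

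Equations of this type appear in Refs. [19,20], where the viscous term has to be evaluated. We need only its sign.

The inequalities for $\Phi$ and $G$ below are meant in integrated form. They are justified by stopping the local martingale and using Fatou's lemma. This is allowed because the functionals are positive, and their drifts are bounded above by a constant or by a multiple of the functional.

Assume that from a time $t_{\rm in}$ onwards only modes with $p\le K$ are forced, with at most their original amplitudes. In any orthonormal frame the curvatures $g_i=\partial_i^2\theta$ obey

$$\mathrm dg_i=\big(\nu\nabla^2g_i-\mathbf v\cdot\nabla g_i-|\nabla\partial_i\theta|^2\big)\mathrm dt+\mathrm d\,\partial_i^2W.$$

They have $b\le-g_i^2$ and $\kappa=D_K$. This Riccati structure also underlies the Oleinik–Kruzhkov estimate used in Ref. [9].

For a time scale $\tau$ we put $y_i=\tau g_i$ and $\Phi=\sum_ie^{y_i}$. Since $\tau\nabla\cdot\mathbf v=\sum_iy_i$, Chebyshev's sum inequality gives

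$$\tau(\nabla\cdot\mathbf v)\,\Phi\le d\sum_iy_ie^{y_i}.\tag{3.3}$$

If $\tau^3D_K\le C$, Eqs. (3.2) and (3.3) imply

$$\tau\frac{\mathrm d}{\mathrm dt}\langle\Phi\rangle\le\sum_i\big\langle(d\,y_i-y_i^2+C)e^{y_i}\big\rangle\le C-\frac12\sum_i\big\langle(y_i)_+^2e^{y_i}\big\rangle.$$

Let $m=\langle\Phi\rangle/d$. We have $m\ge1$ because $\overline{y_i}=0$. The function $u\,(\log u)_+^2$ is convex, so Jensen's inequality gives $\tau\dot m\le C-\frac12m\log^2m$. The function $\exp[\sqrt{2C}+2\tau/(t-t_{\rm in})]$ is a supersolution and is infinite at $t_{\rm in}$. Whatever the state at $t_{\rm in}$, we conclude that

$$\langle\Phi\rangle\le C\qquad\text{for }t\ge t_{\rm in}+\tau/2.\tag{3.4}$$

Now let $\psi$ be a forced passive scalar, with $b=0$ and $\kappa=\sigma^2$. Its moment equation does not close, because it contains $\nabla\cdot\mathbf v$. The equation for

$$G=e^{\lambda\psi}(1+\Phi)$$

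does close. For the term $e^{\lambda\psi}$ we use $\nabla\cdot\mathbf v\le\Phi/\tau$. The fields $\lambda\psi+y_i$ have $\kappa=2\lambda^2\sigma^2+2\tau^2D_K$, and for them we use Eq. (3.3) and $d\,y-y^2\le d^2/4$. For every $\tau>0$ and real $\lambda$ this gives

$$\frac{\mathrm d}{\mathrm dt}\langle G\rangle\le\Big(\frac{1+d^2/4}\tau+\tau^2D_K+\lambda^2\sigma^2\Big)\langle G\rangle.\tag{3.5}$$

## 3.2 Flow equation

We fix $K\ge1$ and $T\ge2K^{-z}$, and define

$$K_j=2^jK,\qquad\tau_j=2^{-j}K^{-z},\qquad t_j=T-2\tau_0+2\tau_j.$$

Then $\tau_j^3D_{K_j}\le C$ and $t_j-t_{j+1}=\tau_j$. For $j\ge1$, shell $j$ consists of the modes $K_{j-1}<p\le K_j$.

Let $\theta^{(j)}$ be the solution in which every shell $i>j$ is switched off at its time $t_i$. The initial data and the Brownian motions are unchanged. We have $\theta^{(j)}=\theta$ once $K_j\ge\Lambda$, and we write $\theta_K=\theta^{(0)}$.

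To pass from $\theta^{(j-1)}$ to $\theta^{(j)}$ we multiply shell $j$ by $a\in[0,1]$ during $[t_j,T]$. The derivative $\psi=\partial_a\theta$ of the interpolating solution obeys the exact flow equation

$$\mathrm d\psi=(\nu\nabla^2\psi-\mathbf v\cdot\nabla\psi)\,\mathrm dt+\mathrm dW_j,\qquad\psi(t_j)=0.\tag{3.6}$$

Here $W_j$ is the part of $W$ in shell $j$, and $\mathbf v$ is the interpolating velocity. The response to a shell is thus a passive scalar.

No mode above $K_j$ is forced after $t_{j+1}$. Section 3.1 therefore applies with cut-off $K_j$ and $\tau=\tau_j$, and Eq. (3.4) gives $\langle G\rangle\le C$ at time $t_j$. We choose $\lambda=\pm1/(\sigma_{K_j}\sqrt{\tau_j})$. The rate in Eq. (3.5) is then at most $C/\tau_j$, and it acts during $T-t_j\le2^{j+1}\tau_j$. Hence

$$\langle e^{|\lambda\psi(T)|}\rangle\le e^{C2^j}.$$

By Markov's inequality, $|\lambda\psi|$ exceeds $C2^j+s$ with probability at most $e^{-s}$. For every $q\ge1$ we obtain

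$$\|\psi(T)\|_q\le C\,2^j\sigma_{K_j}\sqrt{\tau_j}=C\,K^{-\chi}\,2^{-3hj/2}.$$

We integrate over $a$ and sum over $j$. The series converges because $h>0$. Moreover $\theta_K$ has cut-off $K$ during the last interval of length $\tau_0$, so Eq. (3.4) applies to it. At time $T$ we have

$$\|\theta-\theta_K\|_q\le CK^{-\chi},\qquad\|(\partial_{\mathbf e}^2\theta_K)_+\|_q\le CK^z.\tag{3.7}$$

The second difference $\Delta_r\theta_K$ is $r^2$ times an average of translates of $\partial_{\mathbf e}^2\theta_K$. Choosing $K=\max(1,1/r)$ gives

$$\|(\Delta_r\theta)_+\|_q\le Cr^\chi\qquad\text{for }r\le\pi,\quad T\ge2\min(1,r^z).\tag{3.8}$$

This holds for each direction $\mathbf e$ separately. It also holds for solutions whose period is a multiple of $2\pi$, with the spatial mean taken over the larger cell.

## 3.3 Computing observable quantities

We now take $T\ge2$. Let $u_r=[\theta(\mathbf x+r\mathbf e)-\theta(\mathbf x)]/r$ and $r_j=2^{-j}r$. Repeatedly halving the segment towards either end gives

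$$u_r-\mathbf e\cdot\mathbf v(\mathbf x)=\sum_{j\ge1}\frac{\Delta_{r_j}\theta(\mathbf x+r_j\mathbf e)}{2r_j},\qquad \mathbf e\cdot\mathbf v(\mathbf x+r\mathbf e)-u_r=\sum_{j\ge1}\frac{\Delta_{r_j}\theta(\mathbf x+(r-r_j)\mathbf e)}{2r_j}.\tag{3.9}$$

The sum of the two left-hand sides is $\delta_r$. With Eq. (3.8) and $\langle\delta_r\rangle=0$ we find

$$\|(\delta_r)_+\|_q\le Cr^h,\qquad S_1(r)=2\langle(\delta_r)_+\rangle\le Cr^h.\tag{3.10}$$

This proves the first of Eqs. (2.8). Appendix A deduces from the same identities that

$$\|\mathbf v\|_q\le C,\qquad\mathbb E\sup_{\mathbf x}|\mathbf v|\le C.\tag{3.11}$$

We turn to the negative increments. A large negative jump remains visible at larger separations, since positive increments are too small to cancel it. To use this we define

$$\Pi(r,s)=\frac1r\big\langle(-\delta_r-s)_+\big\rangle.$$

For real $x,y$ and $0<\epsilon\le s$,

$$(-x-s)_++(-y-s)_+\le(-x-y-s+\epsilon)_++(x-\epsilon)_++(y-\epsilon)_+.$$

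If both terms on the left are positive, the first term on the right already exceeds their sum. If only the first is positive, write $-x-s=(-x-y-s+\epsilon)+(y-\epsilon)$. The remaining case is symmetric.

We apply this to two adjacent increments, whose sum is $\delta_{2r}$. By Eq. (3.10), for any $n\ge1$,

$$\Pi(r,s)\le\Pi(2r,s-\epsilon)+C\epsilon^{1-n}r^{nh-1}.$$

We iterate up to a scale $\ell=2^Nr\le1$. In the step $\rho\to2\rho$ we take $\epsilon=c\,s(\rho/\ell)^{h/2}$, with $c$ so small that these shifts add up to at most $s/2$. For $n\ge2/h$ the errors form a convergent geometric series, and

$$\Pi(r,s)\le\Pi(\ell,s/2)+Cs^{1-n}\ell^{nh-1}.\tag{3.12}$$

There are two cases.

- For $r^h\le s\le1$ we choose $s^{1/h}/2<\ell\le s^{1/h}$. Since $\Pi(\ell,s/2)\le S_1(\ell)/\ell\le C\ell^{h-1}$, we get $\Pi(r,s)\le Cs^{1-1/h}$.
- For $s\ge1$ we choose $1/2<\ell\le1$. Then Eq. (3.11) gives $\Pi(r,s)\le Cs^{1-n}$, for arbitrarily large $n$.

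Since $P(\delta_r\le-2s)\le r\,\Pi(r,s)/s$, the second of Eqs. (2.8) follows. It is trivial for $s\le2r^h$. Integrating the tail, we obtain

$$S_q(r)\le C\Big(r^{qh}+r+r\int_{r^h}^1s^{q-1-1/h}\,\mathrm ds\Big).\tag{3.13}$$

These are the upper bounds in Eqs. (2.6) and (2.7). For $h=q=1$, Eq. (3.10) removes the logarithm.

## 3.4 Growth from rest

The difference $Q_r\theta-\theta$ is the average of $\Delta_\rho\theta/2$ over the vectors $\rho\mathbf e$ in the ball of radius $r$. For $T\ge2r^z$ the upper bound in Eq. (2.9) therefore follows from Eq. (3.8).

For $T\le2r^z$ we take $K=1/r$ and remove the shells, from the highest downwards, during the whole of $[0,T]$. No waiting time is needed, since $G=1+d$ for a fluid at rest. With $\tau=\tau_j$ and $\lambda^2=2^j/(\sigma_{K_j}^2T)$, Eq. (3.5) again gives $\langle e^{|\lambda\psi|}\rangle\le e^{C2^j}$. Thus

$$\|\psi\|_1\le C\,2^{j/2}\sigma_{K_j}\sqrt T=C\,2^{-3hj/2}\,r^\chi(T/r^z)^{1/2}.$$

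For the remaining solution, which has cut-off $K$, we use Eq. (3.5) with $\lambda=0$ and $\tau=(K^{3z}T)^{-1/2}$. Both $T/\tau$ and $\tau^2D_KT$ are bounded. Hence $\langle\Phi\rangle\le C$ and

$$r^2\|(g_i)_+\|_1\le Cr^2/\tau=Cr^\chi(T/r^z)^{1/2}.$$

Adding these contributions completes the upper bound in Eq. (2.9).

# 4 Ramps and Shocks

In this section we prove the lower bounds. We first show that a finite fraction of the increments is of size $r^h$. We then show that a fraction of order $r$ is of size one.

## 4.1 Typical increments

Let $h<1$. We introduce a large constant $R$ and set

$$k=R/r,\qquad K=\max\big(Rk,(2/T)^{1/z}\big),\qquad I=\big[T-K^{-z}/(6d),\,T\big].$$

In the inertial range we may assume $2k\le\Lambda$ and $\nu k^\chi\le1/8$.

Let $\theta^a$ be the cut-off solution $\theta_K$ of Section 3.2, with the modes $k<p\le2k$ multiplied by $a$ during $I$. We expand around $a=0$,

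$$\theta_K=\theta^0+\psi-\mathcal R,\qquad\psi=\partial_a\theta^a\big|_{a=0}.$$

By Eq. (2.10), $\theta^a$ is concave in $a$, so $\mathcal R\ge0$. With sums running over $k<p\le2k$, define

$$V_a=\int_I\mathrm dt\sum_{\mathbf p}U(p)\,\big|\mathsf M_a[e^{i\mathbf p\cdot\gamma_t}]\big|^2,\qquad V_*=|I|\sum_{\mathbf p}U(p)\asymp K^{-z}k^{-1-3h}.$$

Then $0\le V_a\le V_*$, and the sum rule (2.13) gives

$$\langle V_*-V_a\rangle\le4\nu k^2|I|\,V_*\le V_*/2.\tag{4.1}$$

The constants in the next three steps do not depend on $R$.

**The response is large.** We condition on all the noise except that of the selected modes during $I$. This fixes $\theta^0$ and $\mathsf M_0$. By Eq. (2.10), $\psi$ is then a centred Gaussian field with variance $V_0$. Using $\sqrt{V_0}\ge V_0/\sqrt{V_*}$ we find

$$\|\psi\|_1=\sqrt{2/\pi}\,\big\langle\sqrt{V_0}\big\rangle\ge\sqrt{V_*/2\pi}.\tag{4.2}$$

**The corrections are small.** Gaussian integration by parts in Eq. (2.10), as in spin-glass interpolation [21], gives

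$$\frac{\mathrm d}{\mathrm da}\langle\theta^a\rangle=-\frac a{2\nu}\langle V_*-V_a\rangle.$$

Since $\langle\psi\rangle=0$, Eq. (4.1) implies $\|\mathcal R\|_1=\langle\theta^0-\theta^1\rangle\le k^2|I|V_*$. The viscosity has cancelled. Together with Eq. (3.7) we have

$$\|\mathcal R\|_1+\|\theta-\theta_K\|_1\le C\sqrt{V_*}\,\Big[(k/K)^{3z/2}+(k/K)^{(1+3h)/2}\Big].\tag{4.3}$$

**The response oscillates within a ball of radius $r$.** Write $e_{\mathbf p}=e^{i\mathbf p\cdot\mathbf x}$, and let $\mathcal T_t$ be the propagator of Eq. (2.11) for $a=0$. Then

$$\|Q_r\psi\|_2^2=\int_I\mathrm dt\sum_{\mathbf p}U(p)\,\|Q_r\mathcal T_te_{\mathbf p}\|_2^2.$$

The adjoint $\mathcal T_t^*$ has a positive kernel, so $|\mathcal T_t^*e_{\mathbf p'}|\le\mu_t\equiv\mathcal T_t^*1$. Appendix B shows that $\|\mu_t\|_2\le C$ on $I$. The Fourier multiplier $\hat Q$ of $Q_r$ satisfies $\sum_{\mathbf p'\in\mathbb Z^d}|\hat Q(\mathbf p')|^2=Cr^{-d}$ by Parseval's identity. Bessel's inequality now gives

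$$\sum_{\mathbf p}\|Q_r\mathcal T_te_{\mathbf p}\|_2^2\le\sum_{\mathbf p'\in\mathbb Z^d}|\hat Q(\mathbf p')|^2\,\|\mathcal T_t^*e_{\mathbf p'}\|_2^2\le Cr^{-d}.$$

The shell contains of order $k^d$ modes, all with comparable $U(p)$. Therefore

$$\|Q_r\psi\|_1\le C(kr)^{-d/2}\sqrt{V_*}.\tag{4.4}$$

We now combine the three steps. Given $\theta^0$, the fields $\pm\psi$ have the same law, so

$$\|(1-Q_r)(\theta^0+\psi)\|_1\ge\|(1-Q_r)\psi\|_1.$$

We have $k/K\le1/R$, $kr=R$ and $z>0$. For a sufficiently large fixed $R$, Eq. (4.2) therefore dominates Eqs. (4.3) and (4.4), and

$$w(r,T)\ge c\sqrt{V_*}\ge c\,r^\chi\min(1,T/r^z)^{1/2}.\tag{4.5}$$

This holds for any initial condition and completes Eq. (2.9).

To pass to the velocity we take $T\ge2$ and use

$$\Delta_\rho\theta(\mathbf x)=\int_0^\rho\delta_\rho(\mathbf x-\rho'\mathbf e)\,\mathrm d\rho'.\tag{4.6}$$

Equation (4.5) at the scale $Nr$ gives $\sup_{\rho\le Nr}S_1(\rho)\ge c(Nr)^h$. On the other hand, cutting $\rho$ into pieces of length $r$ and a remainder gives $S_1(\rho)\le NS_1(r)+Cr^h$. A large fixed $N$ yields $S_1(r)\ge cr^h$.

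Thus $(\delta_r)_+$ has mean at least $cr^h$ and second moment at most $Cr^{2h}$. The Paley–Zygmund inequality implies

$$P(\delta_r\ge cr^h)\ge c,\qquad S_q(r)\ge cr^{qh}\quad\text{for all }q>0.\tag{4.7}$$

## 4.2 Shocks

Here $0<h\le1$. We raise a ridge in the potential at time $t_*=T-3\ge3$ and sort the paths according to the valley they come from. Periodicity forces the dominant valley to change somewhere. This is the topological shock of Refs. [10,22]. We have to show that it stays sharp under a rough force. We write $\operatorname{osc}f=\max f-\min f$.

**Raising the ridge.** Add $a(t)\cos x_1$ to $W$, where $a$ grows linearly from $0$ to $A$ during $[t_*-\tau_A,t_*]$, with $\tau_A\le1$. Call the new solution $\theta'$. The difference $\eta=\theta'-\theta-a\cos x_1$ obeys

$$\partial_t\eta=\nu\nabla^2\eta-\nu a\cos x_1-\tfrac12|\nabla\eta+\mathbf v+a\nabla\cos x_1|^2+\tfrac12|\mathbf v|^2.$$

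The maximum principle and Eq. (3.11) give

$$\mathbb E\sup|\eta(t_*)|\le\tau_A(A+CA+A^2/2),$$

which is at most one for small $\tau_A$. Equation (3.11) also bounds $\mathbb E\operatorname{osc}\theta$. Hence there is a constant $C_0$, independent of $A$, such that the shifted solution satisfies

$$\operatorname{osc}\big[\theta(t_*)-A\cos x_1\big]\le C_0\tag{4.8}$$

with probability at least $1/2$. By the Cameron–Martin formula and the Cauchy–Schwarz inequality, the original solution satisfies Eq. (4.8) with probability at least $c_A=\frac14e^{-A^2/\tau_A}$. Until further notice we condition on such a state at time $t_*$.

**Sorting the paths.** We split $Z(t_*)=Z_0+Z_1+Z_2$ by restricting it to the three sets

$$\cos x_1>0,\qquad x_1\in[\tfrac\pi2,\tfrac{3\pi}2]+4\pi\mathbb Z,\qquad x_1\in[\tfrac{5\pi}2,\tfrac{7\pi}2]+4\pi\mathbb Z.$$

These are the ridges and the two families of alternate valleys. Each part evolves by Eq. (2.10), and is smooth and positive for $t>t_*$. The potentials $\theta_i=-2\nu\log Z_i$ solve Eq. (2.1). Section 3 applies to them from time $t_*+1$ onwards, so they obey Eq. (3.8) at time $T$. Spatial means now run over the doubled cell.

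We next show that the ridges carry little weight. Reversing the paths in Eq. (2.10) gives $\overline{Z(T)}=\overline{Z(t_*)\check Z}$, and likewise for $Z_0$. Here $\check Z=e^{-\check\theta/2\nu}$ is the solution after a time $3$, starting from $1$ and driven by the time-reversed force.

On one third of the volume $\cos x_1\le-1/2$. Equation (4.8) therefore gives $\overline{Z_0(t_*)}/\overline{Z(t_*)}\le3e^{(C_0-A/2)/2\nu}$. At time $T$ we obtain

$$\sup_{\mathbf x}\frac{Z_0}Z\le3\exp\Big[\frac{C_0-A/2+\operatorname{osc}\check\theta+\operatorname{osc}\theta_0+\operatorname{osc}\theta}{2\nu}\Big].$$

By Eq. (3.11) the sum of the three oscillations has mean at most $C_1$, independently of $A$. We fix $A=2(C_0+2C_1+4)$. Since $\nu\le1$ and $3e^{-2}<1/2$, there is an event $\Omega$ of probability at least $1/2$ on which

$$Z_1+Z_2\ge Z/2\quad\text{everywhere at time }T.\tag{4.9}$$

**Ties between the valleys are rare.** Let $\Psi=\theta_1-\theta_2$ at time $T$, and let $12\nu\le\epsilon\le1/24$. On $\Omega$, wherever $|\Psi|\le\epsilon$, we have $Z_1Z_2/Z^2\ge e^{-\epsilon/2\nu}/16$.

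The two families of valleys are a distance $\pi$ apart. For $\mathbf J$ along the $x_1$ axis with $J=\epsilon/\nu$, such a point has

$$\log\mathsf M[\cosh\mathbf J\cdot(\gamma_{t_*}-\gamma'_{t_*})]\ge\pi J-J/2-\log16\ge J.$$

The left-hand side is non-negative everywhere, and by Eq. (2.12) its mean is $6\nu J^2$. Therefore

$$P(\Omega,\ |\Psi|\le\epsilon)\le6\epsilon.\tag{4.10}$$

**The dominant valley changes.** Let $\varsigma=\operatorname{sign}\Psi$ where $|\Psi|>\epsilon$, and $\varsigma=0$ elsewhere. A translation by $2\pi$ along $x_1$ exchanges $Z_1$ and $Z_2$, and so reverses $\varsigma$. All Fourier modes of $\varsigma$ thus have $p\ge1/2$. Define

$$\mathcal N(\boldsymbol\rho)=\big\langle1_\Omega\,|\varsigma(\mathbf x+\boldsymbol\rho)-\varsigma(\mathbf x)|\big\rangle\ \ge\ \mathbb E\Big[1_\Omega\sum_{\mathbf p}|\hat\varsigma(\mathbf p)|^2(1-\cos\mathbf p\cdot\boldsymbol\rho)\Big].$$

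The average of $\mathcal N$ over a ball of radius at least one exceeds $c\langle1_\Omega\varsigma^2\rangle\ge c(1/2-6\epsilon)\ge c/4$. Also $\mathcal N(n\boldsymbol\rho)\le n\mathcal N(\boldsymbol\rho)$ for positive integers $n$. Hence its average over the ball of radius $r$ is at least $c_1r$, where $c_1\le1$ does not depend on $\epsilon$.

We choose $\epsilon=c_1r/24$, which is allowed for $r\ge C\nu$. We draw $\boldsymbol\rho=\rho\mathbf e$ uniformly from the ball of radius $r$. By Eq. (4.10), the zeros of $\varsigma$ contribute at most $12\epsilon=c_1r/2$ to $\mathcal N$. It follows that

$$P\big(\Omega,\ \varsigma(\mathbf x)\,\varsigma(\mathbf x+\boldsymbol\rho)=-1\big)\ge c_1r/4.\tag{4.11}$$

**Each change is a shock.** On this event suppose that $\Psi(\mathbf x)<-\epsilon$ and $\Psi(\mathbf x+\boldsymbol\rho)>\epsilon$. The other case is symmetric. By Eq. (4.9), $\theta(\mathbf x)\ge\theta_1(\mathbf x)-2\nu\log4$. We also have $\theta\le\theta_1$ and $\theta\le\theta_2$ everywhere. Thus

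$$\begin{aligned}\Delta_\rho\theta(\mathbf x)&\le\theta_1(\mathbf x-\boldsymbol\rho)+\theta_2(\mathbf x+\boldsymbol\rho)-2\theta_1(\mathbf x)+4\nu\log4\\&=\Delta_\rho\theta_1(\mathbf x)-\Psi(\mathbf x+\boldsymbol\rho)+4\nu\log4\ \le\ \Delta_\rho\theta_1(\mathbf x)-\epsilon/2.\end{aligned}$$

Equation (3.8) with $q=2/h$ gives $P(\Delta_\rho\theta_i>\epsilon/4)\le Cr^2$. For small $r$ this is negligible compared with Eq. (4.11).

We now remove the conditioning, at the cost of the constant factor $c_A$. There is then some $\rho\le r$ with $P(\Delta_\rho\theta\le-cr)\ge cr$. We use Eq. (4.6), the identity $\delta_\rho(\mathbf x)=\delta_r(\mathbf x)-\delta_{r-\rho}(\mathbf x+\rho\mathbf e)$ and Eq. (3.10). For $q\ge1$ they give

$$c\,r^{1/q}\le\|(\delta_\rho)_-\|_q\le\|\delta_r\|_q+Cr^h.$$

When $qh>1$ the last term is negligible for small $r$, and

$$S_q(r)\ge c\,r.\tag{4.12}$$

For $h<1$, Eqs. (4.7) and (4.12) complete the proof of Eqs. (2.6) and (2.7).

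For $h=1$ the Cauchy–Schwarz inequality gives $S_1\ge S_2^2/S_3\ge cr$. Equation (4.7) then follows from the Paley–Zygmund inequality as before.

At $\beta=-d-2$, Eq. (3.1) holds with every $h<1$, and so do Section 3 and the present subsection. We again get $S_q\asymp r$ for $q>1$, and $S_1\ge cr$. The Paley–Zygmund inequality gives $P(\delta_r\ge cr)\ge cr^{2-2h}$. Letting $h\to1$ yields $\zeta_q=\min(q,1)$.

# 5 Implications for the Fixed Points

In this section we compare the exact exponents with earlier predictions. Apart from the boundary values of $\beta$, our result reads as follows.

| Forcing exponent | $\chi$ | $\zeta_2$ |
|---|---|---|
| $-d-\frac12<\beta<1-d$ | $(4-d-\beta)/3\in(1,\frac32)$ | $2(\chi-1)$ |
| $-d-2<\beta<-d-\frac12$ | $(4-d-\beta)/3\in(\frac32,2)$ | $1$ |
| $\beta<-d-2$ | $2$ | $1$ |

**The line and its end point.** The RG value $\chi=(4-d-\beta)/3$, with $\chi+z=2$ [4,5], is exact for $1<\chi<2$ when the exponents are defined through the width $w$. Reference [7] left open where this line stops. It stops at $\beta=-d-2$ in every dimension, and the exponents $\zeta_q$ are constant beyond that point. This agrees with the bound $z\geq0$ that emerged from the truncation.

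**The two-point function.** In Ref. [7], $\chi$ is read off from $S_2\sim r^{2(\chi-1)}$. For $\chi>3/2$ shocks dominate $S_2$, and the two definitions differ. None of the forces considered here gives $\zeta_2>1$. For $d=1$, the part $1<\chi<3/2$ of the continuum of Ref. [7] is thus realised as a law for $S_2$, while the part $3/2<\chi<2$ is not realised by any $\beta<0$.

An isolated fixed point was tentatively associated there with $\beta=-5$. For $d=1$ the exponents $\zeta_q$ show nothing special at that value.

**The Kolmogorov case.** Our bounds survive the limit $\nu\to0$, $\Lambda\to\infty$. Equation (3.8) bounds $\theta-\bar\theta$ on average in the Besov spaces $B^s_{1,1}$ with $1<s<\chi$, which embed compactly in $W^{1,1}$. Together with Eq. (3.11), this shows that the laws of $\mathbf v$ have limit points and that all $S_q$ converge along the corresponding sequences.

For $d=1$ and $\beta=-1$, any such limit has $S_2\asymp r^{2/3}$, the real-space form of the $p^{-5/3}$ spectrum. The steady state also obeys the von Kármán–Howarth relation [13,15], which in our normalisation reads

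$$\langle\delta_r^3\rangle=6\nu S_2'(r)-12\sum_{1\le p\le\Lambda}\frac{\sin pr}{p^2}.$$

The viscous term tends to zero as a distribution because $S_2$ is bounded. Mitra et al. [13] explained their apparent multiscaling by assuming, on numerical grounds, that $\langle(\delta_r)_+^3\rangle$ scales as $r$. Equations (3.10) and (4.7) prove this assumption. Since $S_3=2\langle(\delta_r)_+^3\rangle-\langle\delta_r^3\rangle$, every limiting steady state satisfies

$$S_3(r)=12\,r\log(1/r)+O(r).$$

The logarithm in Eq. (2.7) therefore cannot be dropped in general.

# 6 Conclusions and Outlook

We have obtained the structure function exponents of all positive orders for Burgers turbulence with a potential power-law force, for every $\beta<1-d$ and in every dimension. The scaling is bifractal. Moments of order below $1/h$ follow the force and those above follow the shocks.

The central step is the flow equation (3.6). The response to one shell is a passive scalar, and its exponential moments close when they are combined with those of the curvature. The sum over shells converges for $h>0$, which is the regime that perturbation theory does not reach.

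Three questions remain open.

1. We have not treated vortical forces for $d>1$, so the prediction of Ref. [7] for that case is neither proved nor excluded. The velocity gradient is then not symmetric, and the sign $b\le-g_i^2$ used in Section 3.1 is lost.
2. For $\beta\ge1-d$ the sum over shells diverges. For $d=1$ this leaves out the part $1/2<\chi\le1$ of the continuum.
3. We expect the tail bound (2.8) to be sharp for all $r^h\ll s\ll1$. This would establish the logarithm at $q=1/h$ for every $h<1$. It would require a version of Section 4.2 that is localised to an arbitrary scale.

# Appendices

## A Bounds on the velocity

In this appendix we prove Eq. (3.11). We take $\mathbf e$ along the axis $i$ and $r=2\pi$ in Eq. (3.9). Periodicity gives $u_r=0$. Both $v_i$ and $-v_i$ are then sums of translates of $\Delta_{r_j}\theta/(2r_j)$, and Eq. (3.8) gives

$$\|v_i\|_q\le C\sum_jr_j^h\le C.$$

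The function $f=(\Delta_{r_j}\theta)_+$ therefore satisfies $\|f\|_q\le Cr_j^\chi$ and $\|\nabla f\|_q\le C$. For $q>d$ the Gagliardo–Nirenberg inequality on the torus states that

$$\sup|f|\le C\,\|f\|_{L^q}^{1-d/q}\,\|f\|_{W^{1,q}}^{d/q}.$$

With Hölder's inequality this gives $\mathbb E\sup f\le Cr_j^{\chi(1-d/q)}$. We choose $q$ so large that the exponent exceeds one. The series for $\pm v_i$ then gives $\mathbb E\sup|v_i|\le C$.

## B Density of the backward paths

In this appendix we bound $\mu_t=\mathcal T_t^*1$ on the interval $I$ of Section 4.1. In the backward time $t'=T-t$,

$$\partial_{t'}\mu=\nabla\cdot(\mathbf v\mu)+\nu\nabla^2\mu,\qquad\mu|_{t'=0}=1.$$

Put $\tau'=K^{-z}/d$ and $g=\nabla\cdot\mathbf v$. The flow has had cut-off $K$ since time $T-K^{-z}$. Equation (3.4) and convexity thus give $\langle e^{\tau'g}\rangle\le\langle\Phi\rangle/d\le C$ on $I$.

As in Gross's hypercontractivity argument [23], we use a time-dependent exponent $n(t')>1$. Integration by parts gives, in each realisation,

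$$\frac{\mathrm d}{\mathrm dt'}\overline{\mu^n}\le(n-1)\,\overline{g\mu^n}+\dot n\,\overline{\mu^n\log\mu}.$$

Young's inequality states that $\tau'g\,\mu^n\le e^{\tau'g}+n\mu^n\log\mu$. We choose $\dot n=-n(n-1)/\tau'$ and $n(0)=3$. The logarithmic terms cancel, leaving

$$\frac{\mathrm d}{\mathrm dt'}\overline{\mu^n}\le\frac{n-1}{\tau'}\,\overline{e^{\tau'g}}.$$

For $t'\le\tau'/6=|I|$ we have $2\le n\le3$. Integrating and averaging, we obtain $\langle\mu^2\rangle\le1+\langle\mu^n\rangle\le C$.
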